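\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qu}[thm]{Problem}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\FF}{\mathbb{F}_2}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}

\title{Non-realizability of the mapping class group as homologically trivial homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Mod(S_g)$ be the mapping class group of the closed orientable surface of genus $g$. Behind the Nielsen realization problem lies the question of which manifolds this group can act on by homeomorphisms. We show that for $g\ge 6n$, an action on a connected $n$-manifold is trivial as soon as it is trivial on mod $2$ homology. No compactness, smoothness or invariant measure is assumed. For $g\ge 3n$ we show that every action on $\RR^n$ or $S^{n-1}$ is trivial, as is every action on a connected $n$-manifold with a global fixed point. These bounds are optimal up to a constant factor. The proof replaces the large elementary abelian subgroups that $\Mod(S_g)$ lacks by a Klein four-group that exists only in its stable homology.
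\end{abstract}

\section{Introduction}

Let $S_g$ be the closed orientable surface of genus $g$, and let $\Mod(S_g)=\pi_0(\Homeo_+(S_g))$. The Nielsen realization problem asks whether $\Mod(S_g)$, or a given subgroup, acts on $S_g$ in the prescribed isotopy classes. For large $g$, Morita \cite{Mor} showed that the whole group has no such action by diffeomorphisms, and Markovic \cite{Mar} ruled out homeomorphisms. Chen--Markovic \cite{CM} and Chen \cite{Che} ruled out area-preserving realizations of the Torelli group and of the pure braid group. See \cite{MT} for a survey. Each of these theorems excludes one particular kind of action. The general question is the analogue for mapping class groups of Zimmer's problem for lattices, and is studied in \cite{FH,CL,CS}.

\begin{qu}[Actions of the mapping class group]
On which manifolds does $\Mod(S_g)$ act nontrivially by homeomorphisms? In particular, what is the least dimension of such a sphere or Euclidean space?
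\end{qu}

There are two familiar kinds of examples. First, $\Mod(S_g)$ acts on $H_1(S_g;\RR)=\RR^{2g}$ and on the sphere $S^{2g-1}$ of rays in it, by homeomorphisms isotopic to the identity. (Wang \cite{Wan} constructs a faithful action on $S^{2g-1}$.) Second, there are actions in very small dimension that are visible on homology. Every finite quotient of $\Mod(S_g)$ acts on a surface, and $\Mod(S_g)$ itself acts on the unit tangent bundle of $S_g$; see \cite{Sou}.

In the other direction, Franks--Handel \cite{FH} and Korkmaz \cite{Kor} proved that for $g\ge3$ every complex linear representation of dimension less than $2g$ is trivial. Franks--Handel also treated actions on $S^2$ and on the torus, and Chen--Salter \cite{CS} treated actions on $\RR^2$ and $\RR^3$. Chen--Lanier \cite{CL} proved that for each $n$, only finitely many of the groups $\Mod(S_g)$ act nontrivially on $S^n$. We know of no earlier lower bound on the dimension that is linear in $g$, even for spheres.

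In this paper we prove such a bound for all manifolds at once: in a linear range of dimensions, only the second kind of action exists. Manifolds are topological, Hausdorff, second countable and without boundary. They need not be compact, orientable or of finite type.

\begin{thm}\label{main}
Let $M$ be a connected manifold of dimension $n\ge1$, and let $g\ge 6n$. Every action of $\Mod(S_g)$ on $M$ by homeomorphisms that is trivial on $H_*(M;\FF)$ is trivial. In particular, $\Mod(S_g)$ has no nontrivial homomorphism to the group $\Homeo_0(M)$ of homeomorphisms isotopic to the identity.
\end{thm}

The constant improves for spheres and Euclidean spaces. When there is a fixed point, no homological hypothesis is needed.

\begin{thm}\label{spheres}
Let $n\ge2$ and $g\ge 3n$. An action of $\Mod(S_g)$ by homeomorphisms on a connected manifold $M$ is trivial in each of the following cases:
\begin{enumerate}
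\item $M$ is an $n$-manifold with the mod $2$ homology of a point, such as $\RR^n$;
\item $M$ is a closed $(n-1)$-manifold with the mod $2$ homology of $S^{n-1}$;
\item $M$ is any $n$-manifold, and the action has a global fixed point.
\end{enumerate}
\end{thm}

\begin{cor}\label{betti}
Let $M$ be a connected manifold of dimension $n\ge 1$. If $g\ge 6n$ and $\dim H_i(M;\FF)<2g$ for every $i$, then every homomorphism $\Mod(S_g)\to\Homeo(M)$ is trivial.
\end{cor}

Thus for $g\ge6$, the least $n$ for which $\Mod(S_g)$ acts nontrivially on $\RR^n$ satisfies $g/3<n\le 2g$. This determines its order of growth, but we do not find its exact value. The bound on Betti numbers in Corollary \ref{betti} is nearly sharp, since the unit tangent bundle of $S_g$ has first mod $2$ Betti number $2g+1$. The results extend to manifolds with boundary by passing to the interior or, for Theorem \ref{spheres}(3), to the double. They concern the full mapping class group, and say nothing about its torsion-free subgroups.

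\para{Comparing with earlier methods}
As observed in \cite{Che}, the standard tools for realization problems are Thurston stability and torsion. For $C^1$ actions, Theorem \ref{spheres}(3) follows from \cite{FH} and Thurston stability \cite{Thu}, but that argument needs derivatives. For homeomorphisms, the known analogues of Theorem \ref{spheres} for $\mathrm{SL}_k(\ZZ)$ and $\mathrm{Aut}(F_k)$ \cite{Par,BV} apply Smith theory to subgroups $(\ZZ/p)^r$ whose rank grows linearly in $k$. The mapping class group has no such subgroups. By the Riemann--Hurwitz formula, $(\ZZ/p)^r$ with $r\ge 2$ acts faithfully on $S_g$, preserving orientation, only if $p^{r-2}$ divides $g-1$. So $r\le 3$ whenever $g-1$ is square-free.

We use a single Klein four-group, and modify it using the infinite loop space structure on the stable homology of $\Mod(S_g)$, which was discovered by Tillmann \cite{Til}. Our vanishing result, Proposition \ref{vanishing}, is a finite-range cohomological analogue of Miller's theorem \cite{Mil} and Zabrodsky's lemma \cite{Zab}. The principle that infinite loop spaces have few maps to finite-dimensional targets goes back to that work; see also \cite{McG}. We prove what we need directly.

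\para{Organization of the paper}
\begin{itemize}
\item In Section 2, we prove two vanishing results over $\RP^\infty\times\RP^\infty$.
\item In Section 3, we construct the modified Klein four-group and discuss configuration spaces.
\item In Section 4, we outline the argument and prove the theorems.
\end{itemize}

\section{Fibrations over a product of projective spaces}

Homology and cohomology have coefficients in $\FF$ unless stated otherwise. Let $B=\RP^\infty$, with base point $*=\RP^0$. Write
\[
H^*(B)=\FF[u],\qquad H^*(B\times B)=\FF[s,t],
\]
where $s$ and $t$ come from the first and second factor. We call $B\times *$ and $*\times B$ the \emph{axes} of $B\times B$.

\subsection{Leading terms}
For any space $N$ we have $H^*(B\times N)=\FF[s]\otimes H^*(N)$. For a nonzero class $y$ in this ring, let $\deg_s y$ be its degree as a polynomial in $s$.

\begin{lem}\label{leading}
If $y\neq0$ and $\deg_s y=k$, then $\Sq^k y\ne0$ and $\deg_s\Sq^k y=2k$.
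\end{lem}
\begin{proof}
Write $y=\sum_{i\le k}s^iy_i$ with $y_k\ne0$. By the Cartan formula,
\[
\Sq^k y=\sum_{i\le k}\ \sum_{l\le i}\binom{i}{l}s^{i+l}\Sq^{k-l}y_i .
\]
The exponent $i+l$ is at most $2k$. Equality holds only for $i=l=k$, which gives the term $s^{2k}y_k$.
\end{proof}

\subsection{A vanishing theorem}
The following proposition is the main tool of the paper.

\begin{prop}\label{vanishing}
Let $m\ge1$. Let $\mathcal E\to P$ be a fibration over a path-connected space, whose fiber $N$ satisfies
\[
H^i(N)=0\qquad\text{for } m<i\le 2m .
\]
Let $f:B\times B\to P$ be a map that is null-homotopic on both axes. Then for every $x\in H^1(\mathcal E)$, the class $x^{m+1}$ pulls back to zero on the total space $E=f^*\mathcal E$.
\end{prop}

We first set up notation. Let $\pi:E\to B\times B$ be the projection, and put
\[
E_j=\pi^{-1}(B\times\RP^j),\qquad E_j'=\pi^{-1}(*\times\RP^j).
\]
We write $s,t,x$ also for the pullbacks of these classes to $E_j$ and $E_j'$.

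The null-homotopy on the first axis gives a fiber homotopy equivalence $E_0\simeq B\times N$. Under it, the map $E_0\to\mathcal E$ is homotopic to the projection to $N$ followed by the inclusion of a fiber. Hence
\[
A:=H^*(E_0)=\FF[s]\otimes H^*(N).
\]
The kernel of the restriction $A\to H^*(E_0')$ is $sA$, and $x$ restricts to a class $\bar x\in 1\otimes H^1(N)$. Since $m<m+1\le 2m$, we have $\bar x^{m+1}=0$. In the same way, the null-homotopy on the second axis identifies $(E_j',E_{j-1}')$ with $(\RP^j,\RP^{j-1})\times N$ up to homotopy. Therefore
\begin{equation}\label{axis}
H^*(E_j')\to H^*(E_{j-1}')\ \text{ is onto},\qquad\text{and}\qquad x^{m+1}=0\ \text{ on } E_j'.
\end{equation}

Let $j\ge1$. Take a characteristic map $D^j\to\RP^j$ of the top cell, and contract $D^j$ to a boundary point lying over $*$. Lifting this contraction gives a map
\[
E_0\times(D^j,S^{j-1})\to(E_j,E_{j-1})
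\]
that covers $B\times D^j\to B\times\RP^j$. It is an isomorphism on relative cohomology, as in the construction of the Serre spectral sequence. So the exact sequence of the pair takes the form
\begin{equation}\label{les}
\cdots\to A^{i-j}\xrightarrow{\ \iota\ }H^i(E_j)\to H^i(E_{j-1})\xrightarrow{\ \delta\ }A^{i+1-j}\to\cdots .
\end{equation}
All the maps commute with Steenrod squares. They are also $H^*(E_j)$-linear, where $H^*(E_j)$ acts on $A$ by restriction to $E_0$. In particular $t$ acts on $A$ by zero. We have $\iota(1)=t^j$.

The sequence \eqref{les} maps to the corresponding sequence for $(E_j',E_{j-1}')$, and on $A$ this map is restriction to $E_0'$. By \eqref{axis}, the connecting map of that second sequence vanishes, and so its map $\iota$ is injective. We conclude that
\begin{equation}\label{divisible}
\operatorname{im}\delta\subset sA,\qquad\text{and}\qquad y\in sA\ \text{ whenever } \iota(y) \text{ vanishes on } E_j'.
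\end{equation}

\begin{lem}\label{degenerate}
For every $j\ge1$, the map $\delta$ vanishes on $H^i(E_{j-1})$ for all $i\le 2m$.
\end{lem}
\begin{proof}
We prove the lemma by induction on $j$, together with the following statement.
\begin{quote}
$(*_j)$ In degrees at most $2m$, the restriction $H^*(E_j)\to A$ is onto, with kernel $tH^*(E_j)$.
\end{quote}
The statement $(*_0)$ is clear. Assume $(*_{j-1})$.

The map $\delta$ kills multiples of $t$. So in degrees $i\le2m$ it factors through maps
\[
\bar\delta:A^i\to A^{i+1-j}.
\]
These commute with multiplication by $s$ and with Steenrod squares, as long as the degrees of the arguments stay at most $2m$. It therefore suffices to show that $\bar\delta$ vanishes on $1\otimes H^q(N)$ for all $q\le2m$.

Suppose not, and take the largest $q\le 2m$ for which some $y\in1\otimes H^q(N)$ has $\bar\delta y\ne0$. The hypothesis on $N$ gives $q\le m$. Let $k=\deg_s\bar\delta y$. Then $k\ge1$ by \eqref{divisible}, and $k\le q+1-j\le m$. Thus $q<q+k\le2m$, and the maximality of $q$ gives
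\[
\Sq^k\bar\delta y=\bar\delta\Sq^ky=0 .
\]
This contradicts Lemma \ref{leading}. So $\delta=0$ in degrees at most $2m$.

It remains to prove $(*_j)$. In these degrees $H^*(E_j)\to H^*(E_{j-1})$ is now onto, and hence so is $H^*(E_j)\to A$. Let $z\in H^i(E_j)$, with $i\le2m$, restrict to zero on $E_0$. By $(*_{j-1})$ and surjectivity, there is $z'\in H^{i-1}(E_j)$ such that $z-tz'$ vanishes on $E_{j-1}$. So $z-tz'=\iota(y)$ for some $y\in A^{i-j}$. Lift $y$ to $z''\in H^{i-j}(E_j)$. Then $\iota(y)=z''\iota(1)=t^jz''$, and $z$ is a multiple of $t$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{vanishing}]
The restriction $H^{m+1}(E)\to H^{m+1}(E_j)$ is injective for large $j$. So it suffices to show, by induction on $j$, that $x^{m+1}=0$ on $E_j$. We have seen this for $j=0$.

Suppose that it holds on $E_{j-1}$. Then on $E_j$ we have $x^{m+1}=\iota(y)$ for some $y\in A^{m+1-j}$. By \eqref{axis} and \eqref{divisible}, $y$ lies in $sA$. Suppose that $y\ne0$, and let $k=\deg_sy$, so that $1\le k\le m$. Then
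\[
\iota(\Sq^ky)=\Sq^kx^{m+1}=\binom{m+1}{k}x^k\cdot x^{m+1}=\iota\left(\binom{m+1}{k}\bar x^ky\right).
\]
This is an equation in degree $m+1+k\le2m+1$. By Lemma \ref{degenerate}, $\iota$ is injective into these degrees. Hence
\[
\Sq^ky=\binom{m+1}{k}\bar x^ky .
\]
The left side has degree $2k$ in $s$, by Lemma \ref{leading}. The right side is zero or has degree at most $k$ in $s$. This is a contradiction, so $y=0$.
\end{proof}

\subsection{Stiefel--Whitney classes}
For actions with a fixed point we use a simpler form of the same argument. Recall Wu's formula \cite[Problem 8-A]{MS}: for $0\le i<k$,
\begin{equation}\label{wu}
\Sq^iw_k=\sum_{l=0}^i\binom{k-i+l-1}{l}w_{i-l}\,w_{k+l}.
\end{equation}

\begin{prop}\label{sw}
Let $w_0=1$, and let $w_i\in H^i(B\times B)$, for $1\le i\le2n-1$, be classes that vanish on both axes. Suppose that $w_i=0$ for $i>n$, and that \eqref{wu} holds whenever $i+k\le2n-1$. Then $w_i=0$ for all $i\ge1$.
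\end{prop}
\begin{proof}
Each $w_i$ with $i\ge1$ is divisible by $st$. Suppose that one of them is nonzero, and let $k\le n$ be the largest index with $w_k\neq0$. Write
\[
w_k\equiv s^it^j \pmod{t^{j+1}},\qquad i,j\ge1,\quad i+j=k .
\]
Then $i<k$ and $i+k\le2n-1$, so \eqref{wu} gives $\Sq^iw_k=w_iw_k$. The left side is congruent to $s^{2i}t^j$ modulo $t^{j+1}$. The right side is divisible by $t^{j+1}$, a contradiction.
\end{proof}

\section{The stable homology and configuration spaces}

From now on $g\ge6$ and $\Gamma=\Mod(S_g)$. Recall that $\Gamma$ is perfect \cite[Chapter 5]{FM}. For a $\Gamma$-space $X$, we write $X_\Gamma=X\times_\Gamma E\Gamma$ for the Borel construction, which is a bundle over $B\Gamma$ with fiber $X$.

\subsection{A Klein four-group}
We use the following theorem of Lanier--Margalit \cite[Theorem 1.1]{LM}.

\begin{thm}\label{normal}
For $g\ge3$, every nontrivial element of finite order in $\Mod(S_g)$ that is not a hyperelliptic involution normally generates $\Mod(S_g)$.
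\end{thm}

\begin{lem}\label{klein}
The group $\Gamma$ contains a Klein four-group $V=\{1,a,b,c\}$ such that $a$ and $b$ are conjugate in $\Gamma$, and $c=ab$ normally generates $\Gamma$.
\end{lem}
\begin{proof}
Let $V$ be the normal subgroup of order four in the alternating group $A_4$, and let $\sigma$ be a $3$-cycle. Since $g\ge6$, we can write $g=3k+4l-11$ with $k\ge1$ and $l\in\{2,3,4\}$. Form the list consisting of $k$ copies of $a$, followed by
\[
(\sigma),\qquad(\sigma,\sigma)\qquad\text{or}\qquad(\sigma,\sigma,\sigma^{-1})
\]
according as $l=2,3$ or $4$. The product of the list lies outside $V$, so it has order three. Append the inverse of this product.

We now have $k$ elements of order two and $l$ elements of order three, which generate $A_4$ and have product $1$. They define a connected branched $A_4$-cover of the sphere, with Euler characteristic
\[
12\left(2-\frac k2-\frac{2l}3\right)=2-2g .
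\]
Thus $A_4$ acts faithfully on $S_g$, and so it embeds in $\Gamma$ \cite[Chapter 7]{FM}.

The elements $a,b,c$ are conjugate in $A_4$. If $c$ were hyperelliptic, all three would act by $-I$ on $H_1(S_g;\ZZ)$, which is impossible because $c=ab$. Now apply Theorem \ref{normal}.
\end{proof}

\subsection{Subtracting in the stable homology}
Put
\[
K=\left\lfloor\frac{2g-2}{3}\right\rfloor .
\]
The next statement is the Madsen--Weiss theorem \cite{MW}, combined with Harer's stability theorem \cite{Har} in the range obtained by Boldsen \cite{Bol} and Randal-Williams \cite{RW}. See \cite{Wah} for an account of these ranges.

\begin{thm}\label{stable}
There are a connected infinite loop space $P$ and a map $\alpha:B\Gamma\to P$ that induces an isomorphism on integral homology in degrees at most $K$.
\end{thm}

Here $P=\Omega_0^\infty\mathbb{CP}^\infty_{-1}$, but we will not need this description. The map $\alpha$ is also an isomorphism on mod $2$ homology and cohomology in degrees at most $K$. The space $P$ is simply connected, because $\pi_1(P)$ is abelian and $H_1(\Gamma;\ZZ)=0$.

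\begin{lem}\label{fiber}
Let $X$ be a $\Gamma$-space such that $\Gamma$ acts trivially on $H^*(X)$, and $H^i(X)=0$ for $i>m$. Then the homotopy fiber $N$ of the composite $X_\Gamma\to B\Gamma\to P$ satisfies $H^i(N)=0$ for $m<i<K$.
\end{lem}
\begin{proof}
Let $\Phi$ be the homotopy fiber of $\alpha$. It is connected, since $P$ is simply connected. Suppose that $j\ge1$ is the least degree with $H_j(\Phi)\neq0$. The Serre exact sequence
\[
H_{j+1}(B\Gamma)\to H_{j+1}(P)\to H_j(\Phi)\to H_j(B\Gamma)\to H_j(P)
\]
shows that $j+1>K$. So $H_p(\Phi)=0$ for $0<p<K$.

The space $N$ is the pullback of the bundle $X_\Gamma\to B\Gamma$ to $\Phi$. The group $\pi_1(\Phi)$ acts on $H^*(X)$ through $\Gamma$, hence trivially. So the Serre spectral sequence of $N\to\Phi$ has
\[
E_2^{p,q}=\Hom(H_p(\Phi),H^q(X)).
\]
This vanishes for $0<p<K$ and for $q>m$. Hence it vanishes whenever $m<p+q<K$.
\end{proof}

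For an involution $h\in\Gamma$, let $\varphi_h:B\to P$ be the composite $B=B\langle h\rangle\to B\Gamma\to P$. Let $\Delta:B\to B\times B$ be the diagonal.

\begin{prop}\label{fake}
There is a map $f:B\times B\to P$ that is null-homotopic on both axes and satisfies $f\circ\Delta\simeq\varphi_c$.
\end{prop}
\begin{proof}
Identify $B\times B$ with $BV=B\langle a\rangle\times B\langle b\rangle$, and let $\varphi:B\times B\to P$ be the composite $BV\to B\Gamma\to P$. Its restrictions to the two axes and to the diagonal are $\varphi_a$, $\varphi_b$ and $\varphi_c$. Conjugate homomorphisms induce homotopic maps of classifying spaces, so $\varphi_a\simeq\varphi_b$.

Let $\mu:B\times B\to B$ be induced by the homomorphism $V\to\ZZ/2$ with kernel $\langle c\rangle$. It is homotopic to the identity on each axis, and null-homotopic on the diagonal.

Since $P$ is a connected infinite loop space, the homotopy classes of maps $Y\to P$ form an abelian group, natural in $Y$, whose zero is the class of the constant maps. Define
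\[
f=\varphi-\varphi_a\circ\mu .
\]
Its restrictions to the two axes are $\varphi_a-\varphi_a=0$ and $\varphi_b-\varphi_a=0$. Its restriction to the diagonal is $\varphi_c$.
\end{proof}

\subsection{Configuration spaces}
Let $M$ be a connected manifold of positive dimension. Put
\[
C=\{(p,q)\in M\times M:p\ne q\},
\]
and let $\overline C$ be the quotient of $C$ by the involution that exchanges $p$ and $q$. An action of $\Gamma$ on $M$ induces actions on $C$ and $\overline C$.

We use two standard facts. First, the projection $(M\times M,C)\to M$ is a locally trivial bundle of pairs with fiber $(M,M-p)$. So there is a Thom isomorphism
\begin{equation}\label{thom}
H^i(M\times M,C)\cong H^{i-\dim M}(M),
\end{equation}
which is natural under homeomorphisms. Second, the double cover $C\to\overline C$ has a class $x\in H^1(\overline C)$ and a natural Gysin sequence
\begin{equation}\label{gysin}
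H^{i-1}(\overline C)\xrightarrow{\ x\ }H^i(\overline C)\to H^i(C)\to H^i(\overline C)\xrightarrow{\ x\ }H^{i+1}(\overline C).
\end{equation}

\begin{lem}\label{conf}
\leavevmode
\begin{enumerate}
\item If $\Gamma$ acts on $M$ and the action on $H_*(M)$ is trivial, then the action on $H^*(\overline C)$ is trivial.
\item If $H^i(C)=0$ for $i>m$, then $H^i(\overline C)=0$ for $i>m$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Suppose that $\Gamma$ acts trivially on a submodule $L'$ of a module $L$, and on $L/L'$. Then $\gamma\mapsto\gamma-1$ is a homomorphism from $\Gamma$ to the abelian group $\Hom(L/L',L')$. Since $\Gamma$ is perfect, it acts trivially on $L$.

Now $\Gamma$ acts trivially on $H_*(M\times M)$ by the K\"unneth formula, and hence on $H^*(M\times M)$. It acts trivially on $H^*(M\times M,C)$ by \eqref{thom}. The exact sequence of the pair and the previous paragraph show that it acts trivially on $H^*(C)$. By \eqref{gysin} and induction on $i$, it acts trivially on $H^i(\overline C)$.

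(2) By \eqref{gysin}, multiplication by $x$ is injective on $H^i(\overline C)$ for all $i>m$. Since $\overline C$ is a manifold, its cohomology vanishes in large degrees. So it vanishes in all degrees $i>m$.
\end{proof}

\section{The proofs of Theorems \ref{main} and \ref{spheres}}

\subsection{Outline of the proof}
By Lemma \ref{klein}, it suffices to show that $c$ acts trivially on $M$. This would be obvious if $a$ and $b$ acted trivially. The map $f$ of Proposition \ref{fake} behaves like a Klein four-group in which $a$ and $b$ are trivial while $c$ is unchanged. Our task is to draw the same conclusion from it.

The map $f$ takes values in $P$ rather than in $B\Gamma$, so it does not give an action on $M$. However, if $\Gamma$ acts trivially on homology, then the bundle $\overline C_\Gamma$ descends to a fibration over $P$ whose fiber still has a long gap in its cohomology. Proposition \ref{vanishing} then shows that the class of the double cover is nilpotent over $B\times B$. On the other hand, a point moved by $c$ gives an unordered pair $\{p,cp\}$ fixed by $c$. Along this pair the class of the double cover is not nilpotent.

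When there is a global fixed point, we use its Stiefel--Whitney classes in place of the configuration space.

\subsection{Homologically trivial actions}

\begin{thm}\label{general}
Let $m\ge1$ and $g\ge3m+3$. Let $M$ be a connected manifold of positive dimension with $H^i(C)=0$ for $i>m$. Then every action of $\Gamma$ on $M$ that is trivial on $H_*(M)$ is trivial.
\end{thm}
\begin{proof}
The inequality $g\ge3m+3$ gives $K\ge2m+1$. Replace the composite $\overline C_\Gamma\to B\Gamma\to P$ by a fibration $\mathcal E\to P$, with $\mathcal E\simeq\overline C_\Gamma$. By Lemmas \ref{conf} and \ref{fiber}, its fiber $N$ satisfies $H^i(N)=0$ for $m<i\le2m$.

Let $x\in H^1(\mathcal E)$ be the class of the double cover $C_\Gamma\to\overline C_\Gamma$, and let $f$ be the map of Proposition \ref{fake}. By Proposition \ref{vanishing},
\begin{equation}\label{nil}
x^{m+1}=0\quad\text{on } f^*\mathcal E .
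\end{equation}

Suppose that $c$ moves a point $p\in M$. Then $\{p,cp\}\in\overline C$ is fixed by $c$. It therefore defines a map
\[
\beta:B=B\langle c\rangle\to\overline C_\Gamma\simeq\mathcal E
\]
that lifts $\varphi_c$. The element $c$ exchanges the two points $(p,cp)$ and $(cp,p)$ of $C$ above $\{p,cp\}$. So the double cover pulls back under $\beta$ to the connected double cover of $B$, that is, $\beta^*x=u$.

Since $\varphi_c\simeq f\circ\Delta$, the homotopy lifting property shows that $\beta$ is homotopic to a lift of $f\circ\Delta$. Such a lift factors through $f^*\mathcal E$. Now \eqref{nil} gives $u^{m+1}=0$ in $\FF[u]$, which is false. Hence $c$ acts trivially, and by Lemma \ref{klein} so does $\Gamma$.
\end{proof}

\subsection{Stiefel--Whitney classes at a fixed point}
Let a group $G$ act on an $n$-manifold $M$ and fix a point $z$. The cohomology of the pair $(M,M-z)$ is $\FF$, concentrated in degree $n$. So $H^*(M_G,(M-z)_G)$ is a free $H^*(BG)$-module on a Thom class $U$ of degree $n$. Define $w_i\in H^i(BG)$ by
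\[
\Sq^iU=w_iU .
\]
These classes are natural under restriction to subgroups, and $w_i=0$ for $i>n$.

They also satisfy \eqref{wu}. Indeed, apply the Adem relation for $\Sq^i\Sq^k$ to $U$ and use the Cartan formula. By induction on $k$ and then on $i$, this expresses $\Sq^iw_k$ as a universal polynomial in $w_1,w_2,\dots$. The Stiefel--Whitney classes are algebraically independent in $H^*(BO)$, so this polynomial is the one that holds for vector bundles.

The next lemma is a form of classical Smith theory; we include a proof. We write $H_c^*$ for \v Cech cohomology with compact supports \cite{Bre}.

\begin{lem}\label{smith}
Let $G=\ZZ/2$ act on a connected $n$-manifold $M$, with $n\ge1$, and fix a point $z$. If $w_i=0$ for all $i\ge1$, then the action is trivial.
\end{lem}
\begin{proof}
Let $Y=(M\times S^{2n})/G$, where $G$ acts antipodally on the sphere. This is a connected $3n$-manifold that fibers over $\RP^{2n}$. The fixed point gives a compact section $X=z\times\RP^{2n}$.

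Restrict the Thom class to $H^n(Y,Y-X)$, and let $\nu$ be its image in $H^n_c(Y)$. By hypothesis, $\Sq^i\nu=0$ for $i\ge1$. The class $u^{2n}U$ generates $H^{3n}(Y,Y-X)$, and this group maps isomorphically to $H_c^{3n}(Y)$ by Poincar\'e duality. Hence
\begin{equation}\label{top}
u^{2n}\nu\ne0 .
\end{equation}

Let $Z$ be the fixed set, and suppose that $W=M-Z$ is nonempty. Then $H^n_c(W)\to H^n_c(M)$ is onto and $H_c^{n+1}(W)=0$, so $H^n_c(Z)=0$. Therefore the restriction of $\nu$ to the closed subset $Z\times\RP^{2n}$ of $Y$ has the form
\[
\sum_{i=1}^nu^i\zeta_i,\qquad\zeta_i\in H_c^{n-i}(Z).
\]
Suppose that this is nonzero, and let $k$ be the largest index with $\zeta_k\ne0$. As in Lemma \ref{leading}, applying $\Sq^k$ gives a class with leading term $u^{2k}\zeta_k$. This term is nonzero because $2k\le2n$, contradicting $\Sq^k\nu=0$.

So $\nu$ restricts to zero on $Z\times\RP^{2n}$. It therefore comes from $H^n_c(Y_W)$, where $Y_W=(W\times S^{2n})/G$ is the complementary open set. The group $G$ acts freely on $W$, so on $Y_W$ the class $u$ is pulled back from the $n$-manifold $W/G$. Hence $u^{n+1}=0$ on $Y_W$, and $u^{n+1}\nu=0$. This contradicts \eqref{top}.
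\end{proof}

\subsection{Finishing the proofs}

\begin{proof}[Proof of Theorem \ref{main}]
The $2n$-manifold $C$ has no compact component, since such a component would be a nonempty proper open and closed subset of the connected space $M\times M$. So $H^i(C)=0$ for $i>2n-1$. Apply Theorem \ref{general} with $m=2n-1$, for which $3m+3=6n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{spheres}]
In cases (1) and (2), each group $H_i(M)$ has dimension at most one, so the action on homology is trivial. In case (1), the isomorphism \eqref{thom} and the exact sequence of the pair show that $C$ has the cohomology of $S^{n-1}$. In case (2), the bundle $C\to M$ has fiber $M-p$, which has the homology of a point. So again $C$ has the cohomology of $S^{n-1}$. In both cases we apply Theorem \ref{general} with $m=n-1$, for which $3m+3=3n$.

In case (3), let $w_i\in H^i(B\Gamma)$ be the classes of the fixed point. The inequality $g\ge3n$ gives $K\ge2n-1$. So for $i\le2n-1$ there is a unique $w_i'\in H^i(P)$ with $\alpha^*w_i'=w_i$. Since $\alpha^*$ is injective in these degrees, the classes $w_i'$ vanish for $i>n$ and satisfy \eqref{wu} whenever $i+k\le2n-1$.

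The classes $f^*w_i'$ inherit these properties, and for $i\ge1$ they vanish on both axes. By Proposition \ref{sw}, they are zero for $i\ge1$. Restricting to the diagonal gives
\[
w_i|_{B\langle c\rangle}=\varphi_c^*w_i'=\Delta^*f^*w_i'=0\qquad\text{for } 1\le i\le n .
\]
By Lemma \ref{smith}, the involution $c$ acts trivially. By Lemma \ref{klein}, so does $\Gamma$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{betti}]
Kielak--Pierro \cite{KP} proved that for $g\ge3$, every projective representation of $\Mod(S_g)$ of dimension less than $2g$, over an algebraically closed field of any characteristic, is trivial. So $\Gamma$ acts by scalars on each $H_i(M)\otimes\overline{\mathbb F}_2$. Since $\Gamma$ is perfect, it acts trivially on each $H_i(M)$. Now apply Theorem \ref{main}.
\end{proof}

\begin{rem}
The proof that $c$ acts trivially used only three facts about $\Gamma$. It is perfect; its classifying space agrees homologically with an infinite loop space up to degree $K$; and it contains a Klein four-group $\{1,a,b,c\}$ in which $a$ and $b$ are conjugate. In any group with these properties, $c$ lies in the kernel of every homologically trivial action on a connected $n$-manifold with $4n-1\le K$.
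\end{rem}

\begin{thebibliography}{McG}

\bibitem[Bol]{Bol} S. Boldsen, \emph{Improved homological stability for the mapping class group with integral or twisted coefficients}, Math. Z. 270 (2012).

\bibitem[Bre]{Bre} G. Bredon, \emph{Sheaf theory}, second edition, Springer, 1997.

\bibitem[BV]{BV} M. Bridson and K. Vogtmann, \emph{Actions of automorphism groups of free groups on homology spheres and acyclic manifolds}, Comment. Math. Helv. 86 (2011).

\bibitem[Che]{Che} L. Chen, \emph{Non-realizability of the pure braid group as area-preserving homeomorphisms}, arXiv:2002.10918.

\bibitem[CL]{CL} L. Chen and J. Lanier, \emph{Constraining mapping class group homomorphisms using finite subgroups}, preprint, 2021.

\bibitem[CM]{CM} L. Chen and V. Markovic, \emph{Non-realizability of the Torelli group as area-preserving homeomorphisms}, arXiv:1904.09490.

\bibitem[CS]{CS} L. Chen and N. Salter, \emph{Global fixed points of mapping class group actions and a theorem of Markovic}, J. Topol. 15 (2022).

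\bibitem[FM]{FM} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem[FH]{FH} J. Franks and M. Handel, \emph{Triviality of some representations of $\mathrm{MCG}(S_g)$ in $\mathrm{GL}(n,\mathbb C)$, $\mathrm{Diff}(S^2)$ and $\mathrm{Homeo}(\mathbb T^2)$}, Proc. Amer. Math. Soc. 141 (2013).

\bibitem[Har]{Har} J. Harer, \emph{Stability of the homology of the mapping class groups of orientable surfaces}, Ann. of Math. 121 (1985).

\bibitem[KP]{KP} D. Kielak and E. Pierro, \emph{On the smallest non-trivial quotients of mapping class groups}, Groups Geom. Dyn. 14 (2020).

\bibitem[Kor]{Kor} M. Korkmaz, \emph{Low-dimensional linear representations of mapping class groups}, J. Topol. 16 (2023).

\bibitem[LM]{LM} J. Lanier and D. Margalit, \emph{Normal generators for mapping class groups are abundant}, Comment. Math. Helv. 97 (2022).

\bibitem[MW]{MW} I. Madsen and M. Weiss, \emph{The stable moduli space of Riemann surfaces: Mumford's conjecture}, Ann. of Math. 165 (2007).

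\bibitem[MT]{MT} K. Mann and B. Tshishiku, \emph{Realization problems for diffeomorphism groups}, arXiv:1802.00490.

\bibitem[Mar]{Mar} V. Markovic, \emph{Realization of the mapping class group by homeomorphisms}, Invent. Math. 168 (2007).

\bibitem[McG]{McG} C. McGibbon, \emph{Infinite loop spaces and Neisendorfer localization}, Proc. Amer. Math. Soc. 125 (1997).

\bibitem[Mil]{Mil} H. Miller, \emph{The Sullivan conjecture on maps from classifying spaces}, Ann. of Math. 120 (1984).

\bibitem[MS]{MS} J. Milnor and J. Stasheff, \emph{Characteristic classes}, Princeton University Press, 1974.

\bibitem[Mor]{Mor} S. Morita, \emph{Characteristic classes of surface bundles}, Invent. Math. 90 (1987).

\bibitem[Par]{Par} K. Parwani, \emph{Actions of $\mathrm{SL}(n,\mathbb Z)$ on homology spheres}, Geom. Dedicata 112 (2005).

\bibitem[RW]{RW} O. Randal-Williams, \emph{Resolutions of moduli spaces and homological stability}, J. Eur. Math. Soc. 18 (2016).

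\bibitem[Sou]{Sou} J. Souto, \emph{A remark on the action of the mapping class group on the unit tangent bundle}, Ann. Fac. Sci. Toulouse Math. 19 (2010).

\bibitem[Thu]{Thu} W. Thurston, \emph{A generalization of the Reeb stability theorem}, Topology 13 (1974).

\bibitem[Til]{Til} U. Tillmann, \emph{On the homotopy of the stable mapping class group}, Invent. Math. 130 (1997).

\bibitem[Wah]{Wah} N. Wahl, \emph{Homological stability for mapping class groups of surfaces}, Handbook of moduli, Vol. III, International Press, 2013.

\bibitem[Wan]{Wan} S. Wang, \emph{A faithful action of the mapping class group $\mathrm{Mod}(S_g)$ on the $(2g-1)$-sphere}, arXiv:2610.10577.

\bibitem[Zab]{Zab} A. Zabrodsky, \emph{On phantom maps and a theorem of H. Miller}, Israel J. Math. 58 (1987).

\end{thebibliography}

\end{document}
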